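\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\Four{\mathfrak F}
\newcommand\Lift{\mathfrak L}
\newcommand\HOM{\mathcal{H}om}
\newcommand\END{\mathcal{E}nd}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\irreg{irreg}
\DeclareMathOperator\rig{rig}
\DeclareMathOperator\Rep{Rep}
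\DeclareMathOperator\Isoc{Isoc}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\coker{coker}

\begin{document}
\title[Fourier transform and lifting of wild ramification]{Local Fourier transform and lifting of wild ramification to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wild ramification on a curve over a finite field lifts to irregular singularities in characteristic zero. Every connection with Frobenius structure over the Robba ring extends to a meromorphic connection on the open disk whose formal slopes equal its $p$-adic slopes. This answers a question of Christol and Mebkhout for such connections, in all ranks and for all $p$. The extension is functorial and preserves cohomology and the irregularity of $\HOM$. The proof uses a $p$-adic version of Arinkin's approach to the local Fourier transform.
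\end{abstract}
\maketitle

\section{Introduction}

Wild ramification in characteristic $p$ and irregular singularities in characteristic zero obey the same formulas. For example, G.~Laumon's local Fourier transform of $\ell$-adic sheaves \cite{La} has a counterpart for formal connections, due to S.~Bloch and H.~Esnault \cite{BE} and to R.~Garc\'ia L\'opez \cite{GL}, and the two transforms have the same effect on ranks and slopes. Parallels of this kind are usually established by proving each theorem twice. One would prefer a functor that turns a wildly ramified local system into a connection with the same numerical invariants.

The theory of $p$-adic differential equations suggests where to look for it. By the local monodromy theorem \cite{An,Ke04,Me}, a representation of the inertia group of $\mathbb F_q((z))$ gives a connection on a thin annulus at the boundary of the $p$-adic open unit disk. G.~Christol and Z.~Mebkhout \cite{CM4} showed that this connection has a \emph{model}, that is, a meromorphic extension to the disk. A model has formal slopes at the origin, but they depend on the model. Christol and Mebkhout asked whether some model has formal slopes equal to the $p$-adic slopes at the boundary; see the recent paper of Y.~Gao \cite{Ga}, which proves inequalities between the two sets of slopes.

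In rank one, such models come from the exponentials of P.~Robba, S.~Matsuda, and A.~Pulita \cite{Ro,Ma95,Pu}. In higher rank, they are known for special equations, such as the Bessel equations \cite{Dw,Sp} and their generalizations studied by D.~Xu with X.~Zhu \cite{XZ} and with L.~Yi \cite{XY}. The difficulty lies with representations that are not induced from characters of tame extensions.

We show that the answer is positive for every connection with Frobenius structure. Moreover, the models can be chosen functorially, so that they have the correct cohomology and the correct irregularity of $\HOM$. By gluing, every overconvergent $F$-isocrystal on a curve over a finite field comes from an algebraic connection with the same singular points, slopes, cohomology, and rigidity index. Through the theory of companions, this gives a lifting of $\ell$-adic local systems as well.

Our starting point is D.~Arinkin's observation \cite{Ar} that a formal connection and its local Fourier transform are the same topological vector space, on which the coordinate and the derivation have exchanged roles. We show that this remains true for analytic sections over a $p$-adic annulus or disk. The resulting transform acts on models, and it restricts to both the origin and the boundary. It is useful because it changes a slope whose denominator is divisible by $p$ into a slope whose denominator is prime to $p$.

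The idea of combining the local Fourier transform with twists and tame extensions in an induction on rank goes back to G.~Henniart's work on the numerical Langlands correspondence \cite{He}. Local Fourier transforms over the Robba ring were constructed by R.~Crew \cite{Cr12} and by T.~Abe and A.~Marmora \cite{AM} using arithmetic $\mathcal D$-modules. We do not use those constructions, because we need a transform that is defined all the way to the center of the disk.

\section{Main results}

\subsection{Notation}
Fix a prime $p$ and a finite extension $K$ of $\Q_p$, with residue field $k$, containing an element $\pi$ such that $\pi^{p-1}=-p$. Put $\omega=|\pi|$. We replace $K$ by a finite extension whenever convenient. In other words, our categories are direct limits over the finite extensions of $K$, and they are $\overline\Q_p$-linear.

For an interval $I\subset[0,\infty)$, let $\cO(I)$ be the ring of analytic functions on $\{|z|\in I\}$. Put
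$$\cB=\cO([0,1))[z^{-1}],\qquad \cR=\bigcup_{\rho<1}\cO((\rho,1)).$$
Thus $\cR$ is the Robba ring, and $\cB$ embeds into both $K((z))$ and $\cR$. A \emph{connection} over one of these rings is a finite free module with a derivation $\partial_z$. We write $H^0$ and $H^1$ for the kernel and cokernel of $\partial_z$. For a connection $N$ over $\cB$, put
$$\widehat N=K((z))\otimes N,\qquad N^{an}=\cO((0,1))\otimes N,\qquad N_\cR=\cR\otimes N.$$
We call $N$ a \emph{model} of $N_\cR$.

Let $\cC$ be the category of connections $M$ over $\cR$ that admit a Frobenius structure: $\varphi^*M\simeq M$, where $\varphi(z)=z^q$ for some power $q>1$ of $p$. Let $G$ be the inertia group of $k((z))$. The local monodromy theorem shows that $\cC$ is closed under subquotients and extensions, and it gives a tensor equivalence \cite[Th\'eor\`eme 7.1.1]{An}
\begin{equation}\label{eq:monodromy}
\cC\simeq\Rep(G\times\mathbb G_a),
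\end{equation}
where $G$ acts through finite quotients. The \emph{$p$-adic slopes} of $M\in\cC$ correspond to the ramification breaks of the representation \cite{Ts,Ma02,An}. Their sum $\irreg(M)$ is the Swan conductor.

Let $\cM$ be the category of connections $N$ over $\cB$ such that $N_\cR\in\cC$. The \emph{formal slopes} of $N$ are the slopes of $\widehat N$, and their sum is $\irreg(\widehat N)$.

\subsection{Models: example}
Suppose that $M\in\cC$ has rank $n$ and slope $1/n$. If $p\nmid n$, then $M$ is the direct image under $z\mapsto z^n$ of a rank one connection generated by $z^a\exp(c/z)$. The same formula defines a model with formal slope $1/n$.

If $p\mid n$, there is no such description. Consider instead the operators
\begin{equation}\label{eq:fourier}
t=\pi\,\partial_z^{-1},\qquad \partial_t=\pi^{-1}\partial_z^2z
\end{equation}
on the vector space $M$. (For $\pi=-1$, these are the formulas of \cite{Ar}.) We will see that they make $M$ into a connection over the Robba ring in the variable $t$, of rank $n+1$ and slope $1/(n+1)$. Since $p\nmid n+1$, this connection has a model of the first kind. Solving \eqref{eq:fourier} for $z$ and $\partial_z$ turns that model into a model of $M$.

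\subsection{Lifting on the disk}

\begin{THEOREM}\label{th:local}
There is an exact functor $\Lift:\cC\to\cM$, preserving the trivial connection, and a functorial isomorphism $(\Lift M)_\cR\simeq M$, with the following properties.
\begin{enumerate}
\item The formal slopes of $\Lift M$ equal the $p$-adic slopes of $M$, with multiplicities.
\item For $M,M'\in\cC$ and $H=\HOM(\Lift M,\Lift M')$, we have
$$\irreg(\widehat H)=\irreg(\HOM(M,M')).$$
\item For the same $H$, the maps
$$H^i(\widehat H)\longleftarrow H^i(H)\longrightarrow H^i(\HOM(M,M'))\qquad(i=0,1)$$
are bijective.
\end{enumerate}
\end{THEOREM}

\begin{corollary}
There is an exact, fully faithful functor from $\Rep(G\times\mathbb G_a)$ to formal connections in characteristic zero that preserves ranks, slopes, irreducibility, $\Ext^1$, and the irregularity of $\HOM$.
\end{corollary}
\begin{proof}
Take $M\mapsto\widehat{\Lift M}$. For irreducibility, note that over an algebraically closed field of constants, a formal connection with only scalar endomorphisms is irreducible.
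\end{proof}

\begin{remark}
Part (2) cannot be strengthened to an equality of slopes. For $p=2$ and the Bessel connection $M$ of rank two, $\END(M)$ has slopes $0,\frac13,\frac13,\frac13$; see \cite{An2}. But if $V$ is a formal connection of rank two, then at least two slopes of $\END(V)$ vanish. In particular, no tensor functor can satisfy (1) in this case.
\end{remark}

\subsection{Lifting on curves and rigidity}
Let $X$ be a smooth projective curve over the ring of integers of $K$, with geometrically connected fibers. Let $D$ be a non-empty finite set of disjoint sections, and put $U=X-D$. Every smooth affine geometrically connected curve over a finite field has the form $U_k$ after a finite extension of $k$. Fix a local coordinate along each $d\in D$.

An overconvergent isocrystal $E$ on $U_k$ gives a connection $E_d$ over $\cR$ for every $d\in D$. Let $\Isoc(U_k)$ be the category of those $E$ for which all $E_d$ lie in $\cC$. It contains the isocrystals underlying overconvergent $F$-isocrystals. For an algebraic connection $V$ on $U_K$, let $V^\dagger$ be its restriction to strict neighborhoods of the tube of $U_k$. The \emph{rigidity index} of $E$ is
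$$\rig(E)=\chi(U)\rk(E)^2+\sum_{d\in D}\bigl(\dim H^0(\END E_d)-\irreg(\END E_d)\bigr).$$
The same formula, applied to the formal completions of $V$, gives the usual rigidity index of $V$ \cite{BE,Ar}.

\begin{THEOREM}\label{th:global}
There is an exact, fully faithful functor $\Lift$ from $\Isoc(U_k)$ to algebraic connections on $U_K$, and a functorial isomorphism $(\Lift E)^\dagger\simeq E$, with the following properties.
\begin{enumerate}
\item At each $d\in D$, the slopes of $\Lift E$ equal the $p$-adic slopes of $E_d$.
\item For all $E,E'$, and $i$, the natural map
$$H^i_{dR}(U_K,\HOM(\Lift E,\Lift E'))\to H^i_{rig}(U_k,\HOM(E,E'))$$
is bijective. In particular, $H^i_{dR}(U_K,\Lift E)=H^i_{rig}(U_k,E)$.
\item $\rig(\Lift E)=\rig(E)$, and $\Lift E$ is irreducible if and only if $E$ is.
\end{enumerate}
\end{THEOREM}

\begin{corollary}\label{co:ladic}
Let $\mathcal F$ be a geometrically irreducible lisse $\overline\Q_\ell$-sheaf on $U_k$, where $\ell\ne p$. Then there is an irreducible connection on $U_{\overline\Q_p}$ with the same rank, the same slopes at every point of $D$, the same Euler characteristic, and the same rigidity index as $\mathcal F$.
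\end{corollary}

In particular, a cohomologically rigid irreducible sheaf on an open subset of $\mathbb P^1_k$ lifts to one of the rigid connections classified in \cite{Ar2}, however small $p$ is.

\subsection{Local Fourier transform}
For a rational number $\beta\ge0$, let $\cC^\beta\subset\cC$ consist of the connections all of whose slopes equal $\beta$. In Section~\ref{sc:radii} we define a full subcategory $\cM^\beta\subset\cM$ of \emph{pure} models; their formal and $p$-adic slopes all equal $\beta$.

\begin{THEOREM}\label{th:fourier}
Let $\beta>0$ and $\beta'=\beta/(1+\beta)$. There are exact equivalences
$$\Four:\cC^\beta\to\cC^{\beta'},\qquad\Four:\cM^\beta\to\cM^{\beta'}.$$
They preserve the underlying vector space, on which the new coordinate and derivation act by \eqref{eq:fourier}, and they multiply the rank by $1+\beta$. For $N\in\cM^\beta$, we have $(\Four N)_\cR=\Four(N_\cR)$, and $\widehat{\Four N}$ is the space $\widehat N$ with the operators \eqref{eq:fourier}.
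\end{THEOREM}

\subsection{Organization}
Section~\ref{sc:disk} collects facts about connections on disks and annuli and estimates the inverse of the derivation. We prove Theorem~\ref{th:fourier} in Section~\ref{sc:fourier} and Theorem~\ref{th:local} in Section~\ref{sc:lifting}. Section~\ref{sc:curves} treats curves.

\section{Connections on disks and annuli}\label{sc:disk}

\subsection{Radii of convergence}\label{sc:radii}
Let $F_r$ be the completion of $K(z)$ for the Gauss norm $|\cdot|_r$. A connection $V$ of rank $n$ over $F_r$ has $n$ subsidiary radii of convergence. They are the radii of convergence, capped at $r$, of an optimal basis of horizontal sections at a generic point \cite[Theorem 11.9.2]{Ke}. We divide them by $r$ and call the resulting numbers in $(0,1]$ the \emph{radii} of $V$.

We use the following standard facts; see \cite[Chapters 6 and 9--12]{Ke}. The first three hold over any complete extension of $K$.
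\begin{enumerate}
\item[(R1)] $V$ is a direct sum of connections each of which has all its radii equal \cite[Theorem 10.6.2]{Ke}. The radii of an extension are those of its two pieces. Radii are unchanged by duality, by $z\mapsto z^{-1}$, by rotations, and by pullback under $[e]:z\mapsto z^e$ for $p\nmid e$. The radii of $V\otimes V'$ are at least the smallest radius of $V\oplus V'$. If all radii of $V$ equal $\rho$ and all radii of $V'$ exceed $\rho$, then all radii of $V\otimes V'$ equal $\rho$.
\item[(R2)] If $\rho$ is the smallest radius of $V$, then the spectral radius of $\partial_z$ on $V$ is $\omega/(r\rho)$. This is also the maximum of $\omega/r$ and the numbers $\limsup|\partial_z^mv|^{1/m}$, where $v$ runs over a basis.
\item[(R3)] The radii of a connection over $\cO(I)$ are continuous in $r$, and the logarithm of their product is concave in $\log r$. Suppose that $I\subset(0,\infty)$ is open, that the $i$ smallest radii are everywhere strictly smaller than the others, and that the logarithm of their product is affine in $\log r$. Then they are separated from the others by a direct sum decomposition \cite[Theorems 11.3.2 and 12.4.2]{Ke}.
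\item[(R4)] If $M\in\cC$ has $p$-adic slopes $\beta_i$, its radii are $r^{\beta_i}$ for $r$ close to $1$. If $N\in\cM$ has formal slopes $\alpha_i$, its radii are $c_ir^{\alpha_i}$ for $r$ close to $0$, with constants $c_i$ \cite{CM3,PP}.
\end{enumerate}

\begin{definition}
A connection over $\cO(I)$, for $I\subset(0,1)$, is \emph{pure of slope $\beta$} if all its radii at $r$ equal $r^\beta$, for every $r\in I$. The category $\cM^\beta$ consists of those $N\in\cM$ for which $N^{an}$ is pure of slope $\beta$.
\end{definition}

By (R4), all formal and $p$-adic slopes of $N\in\cM^\beta$ equal $\beta$. By (R1), $\cM^\beta$ is closed under extensions.

\begin{lemma}\label{lm:rankone}
If $L\in\cM$ has rank one, $p$-adic slope $s$, and formal slope at most $s$, then $L\in\cM^s$.
\end{lemma}
\begin{proof}
Let $h(\tau)$ be minus the logarithm of the radius at $r=e^{-\tau}$. The function $h$ is convex, equals $s\tau$ for small $\tau>0$, and has derivative at most $s$ for large $\tau$. Hence $h(\tau)=s\tau$.
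\end{proof}

\subsection{Comparison of cohomology}
For $N\in\cM$, put $\delta(N)=\irreg(\widehat N)-\irreg(N_\cR)$. The index theorem of Christol and Mebkhout (\cite{CM3}; see also \cite{PP}) says that the spaces $H^i(N)$ are finite-dimensional and
\begin{equation}\label{eq:index}
\dim H^1(N)-\dim H^0(N)=\delta(N).
\end{equation}
Its non-Liouville hypothesis holds because $N_\cR\in\cC$.

\begin{definition}
$N\in\cM$ is \emph{tight} if $\delta(N)=0$ and $H^0(N)=H^0(\widehat N)$.
\end{definition}

\begin{proposition}\label{pp:tight}
Let $N\in\cM$.
\begin{enumerate}
\item $\delta(N)\ge0$. If $N$ is tight, the maps from $H^i(N)$ to $H^i(N_\cR)$ and to $H^i(\widehat N)$ are bijective.
\item A direct sum is tight if and only if its summands are.
\item If $[e]^*N$ is tight and $p\nmid e$, then $N$ is tight.
\item If $N\in\cM^\beta$ with $\beta>0$, then $N$ is tight.
\end{enumerate}
\end{proposition}
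\begin{proof}
(1) The residue pairing identifies the dual of $H^1(N_\cR)$ with $H^0(N_\cR^\vee)$; see \cite[\S\S5--6]{Cr}. A section of $N_\cR^\vee$ that pairs to zero with $N$ has all its Laurent coefficients zero. Therefore $H^1(N)\to H^1(N_\cR)$ is surjective. The map on $H^0$ is injective, and $\dim H^0(N_\cR^\vee)=\dim H^0(N_\cR)$ by \eqref{eq:monodromy}. Thus
$$\dim H^1(N)\ge\dim H^1(N_\cR)=\dim H^0(N_\cR)\ge\dim H^0(N).$$
By \eqref{eq:index}, $\delta(N)\ge0$, and both inequalities are equalities if $\delta(N)=0$. The same argument works with $\widehat N$ in place of $N_\cR$.

(2) follows from (1). For (3), use $\delta([e]^*N)=e\,\delta(N)$ and take $\mu_e$-invariants in $H^0$. For (4), note that $\delta(N)=0$ and $H^0(\widehat N)=0$.
\end{proof}

\subsection{The inverse of the derivation}
We equip a free $\cO(I)$-module with Gauss norms by choosing a basis. The next lemma is in the spirit of Dwork and Robba \cite{DR}.

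\begin{lemma}\label{lm:inverse}
Let $M$ be pure of slope $\beta>0$ over an open interval $I\subset(0,1)$. Let $x=z^\eps$, where $\eps=\pm1$. Then $\partial_x$ is bijective on $M$. For every $r\in I$, the operators $\partial_x^{\pm1}$ are bounded for $|\cdot|_r$, with spectral radii at most $(\omega r^{-\eps-\beta})^{\pm1}$.
\end{lemma}
\begin{proof}
The trivial connection has radius $1$. So it does not embed in $M$, and every extension of it by $M$ splits by (R3). Thus $H^0(M)=H^1(M)=0$. The bound for $\partial_x$ is (R2) in the coordinate $x$.

Choose $\rho$ with $r^{\eps+\beta}<\rho<r^\eps$. Let $x_0$ be a generic point with $|x_0|=r^\eps$, lying in a complete field $\Omega\supset K$. Let $F'$ be the completion of $\Omega(\xi)$ for the Gauss norm of radius $\rho$. The substitution $x=x_0+\xi$ is an isometric embedding of differential fields $F_r\to F'$. Put $V=F'\otimes M$.

A generic point for $F'$ is also generic for $F_r$. Hence all radii of $V$ equal $r^{\eps+\beta}/\rho<1$. By (R1), $\partial=\partial_x$ is bijective on the Banach space $V$, so $\partial^{-1}$ is bounded. The relation $[\partial,\xi]=1$ gives $[\xi,\partial^{-m}]=m\,\partial^{-m-1}$, and therefore
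$$\partial^{-m-1}=\frac1{m!}(\operatorname{ad}\xi)^m(\partial^{-1}).$$
Since $|\xi|=\rho$ and $|m!|\ge\omega^m$, we get $|\partial^{-m-1}|\le(\rho/\omega)^m|\partial^{-1}|$. Now restrict to $M\subset V$ and let $\rho$ decrease to $r^{\eps+\beta}$.
\end{proof}

\section{Fourier transform}\label{sc:fourier}

\subsection{Changing the coordinate}
In \cite{Ar}, a contracting operator on a Tate space makes the space into a module over a power series ring. We need an analytic analogue of this statement.

A \emph{segment} is a compact interval $S\ne\{0\}$ with endpoints in $p^\Q\cup\{0\}$. Then $\cO(S)$ is an affinoid algebra, and its norm is the maximum of the Gauss norms at the non-zero endpoints. We write $S'\Subset S$ if $S'$ lies in the interior of $S$ relative to $[0,\infty)$.

Let $I$ be either $[0,1)$ or an open subinterval of $(0,1)$, and let $M$ be a finite free $\cO(I)$-module. For a segment $S\subset I$, put $M(S)=\cO(S)\otimes M$. Fix a rational number $\gamma>0$, and put $I^\gamma=\{r^\gamma:r\in I\}$.

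\begin{definition}
An \emph{operator of exponent $\gamma$} on $M$ is a family of bounded $K$-linear operators $w$ on the spaces $M(S)$, compatible with restriction, with two properties. First, the spectral radius of $w$ on $M(S)$ is at most $(\max S)^\gamma$. Second, if $0\notin S$, then $w$ is invertible on $M(S)$, and the spectral radius of $w^{-1}$ is at most $(\min S)^{-\gamma}$.
\end{definition}

\begin{proposition}\label{pp:exchange}
Let $w$ be an operator of exponent $\gamma$ on $M$. There is a coherent sheaf $Q$ on $\{|t|\in I^\gamma\}$ and a topological isomorphism $M\simeq Q(I^\gamma)$ that identifies $w$ with multiplication by $t$. The construction commutes with shrinking $I$. If $0\notin I$ and $Q$ is locally free, then $\rk Q=\gamma\rk M$.
\end{proposition}
\begin{proof}
Fix a segment $J\subset I^\gamma$, and let $A=\cO(J)$, with coordinate $t$. For a segment $S\subset I$, consider the operator $w-t$ on the Banach $A$-module $E_S=M(S)\mathbin{\widehat\otimes}_KA$.

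\emph{Step 1: definition of $Q$.} If $S^\gamma$ is disjoint from $J$, then $w-t$ is invertible on $E_S$. The inverse is $-\sum_{m\ge0}w^mt^{-m-1}$ if $S^\gamma$ lies below $J$, and $\sum_{m\ge0}t^mw^{-m-1}$ if it lies above.

Suppose now that $J\Subset(S')^\gamma$, and that $S$ is obtained by attaching a segment $S''$ to one end of $S'$. Laurent expansion splits the exact sequence
$$0\to M(S)\to M(S')\oplus M(S'')\to M(S'\cap S'')\to0,$$
so it remains exact after $\mathbin{\widehat\otimes}A$. Since $w-t$ is invertible on $E_{S''}$ and $E_{S'\cap S''}$, its cokernels on $E_S$ and $E_{S'}$ agree. Consequently,
$$Q(J)=\coker(w-t:E_S\to E_S)$$
does not depend on the choice of $S$ with $J\Subset S^\gamma$.

\emph{Step 2: coherence.} We follow Kiehl's finiteness argument \cite{Ki}. Choose $S'\Subset S$ with $J\Subset(S')^\gamma$, and let $u:M(S)\to M(S')$ be the restriction. By Step~1, the map
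$$(u\otimes1,\;w-t):E_S\oplus E_{S'}\to E_{S'}$$
is surjective. Truncation of Laurent series shows that $u$ is a norm limit of operators of finite rank. Surjectivity is an open condition for operators between Banach spaces, so we may replace $u$ by such an operator. Thus $Q(J)$ is finitely generated over $A$.

Choosing generators gives an open surjection $A^m\oplus E_{S'}\to E_{S'}$. The preimage of $(w-t)E_{S'}$ is the sum of $E_{S'}$ and a submodule of $A^m$, and all submodules of $A^m$ are closed. Hence $w-t$ has closed image, and $Q(J)$ is a finite Banach $A$-module. For $J'\subset J$, it follows that
$$Q(J')=Q(J)\mathbin{\widehat\otimes}_A\cO(J')=Q(J)\otimes_A\cO(J').$$
So the modules $Q(J)$ form a coherent sheaf, whose formation commutes with shrinking $I$.

\emph{Step 3: sections.} For $J\Subset S^\gamma$ and $S_0^\gamma\Subset J$, define continuous maps
$$a:M(S)\to Q(J),\ \ v\mapsto v\otimes1;\qquad b:Q(J)\to M(S_0),\ \ v\otimes f\mapsto f(w)(v|_{S_0}).$$
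The series $f(w)$ converges by the bounds on the spectral radii. Clearly, $ba$ is the restriction map. For $J_0\Subset S_0^\gamma$, the composite $Q(J)\to M(S_0)\to Q(J_0)$ is also the restriction map. Indeed, the elements $v\otimes t^m$ span a dense subspace, and $v\otimes t^m=w^mv\otimes1$ in $Q(J_0)$. Thus the inverse systems $\{M(S)\}$ and $\{Q(J)\}$ are isomorphic, and so are their limits.

\emph{Step 4: rank.} For a bounded operator $u$ and $\eta>0$, let $d(u,\eta)$ be the smallest rank of an operator $u'$ with $|u-u'|\le\eta$. Then
\begin{equation}\label{eq:ideal}
d(u_1uu_2,\,|u_1||u_2|\eta)\le d(u,\eta).
\end{equation}
Fix $r\in I\cap p^\Q$, and put $S(c)=[rp^{-c},rp^c]$ for small rational $c>0$. Let $u$ be the restriction $\cO(S(c'))\to\cO(S(c))$, where $c'>c$. The monomials $z^j$ are orthogonal for both norms, and $u$ multiplies the norm of $z^j$ by $p^{-(c'-c)|j|}$.

It follows that $d(u,\eta)$ is the number of $j$ for which this factor exceeds $\eta$. Indeed, truncation gives the upper bound, and any $u'$ with $|u-u'|\le\eta$ is injective on the span of these monomials. For the restriction map of a free module of rank $n$, we similarly get
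$$d(u,\eta)\sim\frac{2n\log_p(1/\eta)}{c'-c}\qquad(\eta\to0).$$
If $c_0<c_1<c_2<c_3$, then Step~3 factors $M(S(c_3))\to M(S(c_0))$ through $Q(S(c_2)^\gamma)\to Q(S(c_1)^\gamma)$. By \eqref{eq:ideal},
$$\frac{\rk M}{c_3-c_0}\le\frac{\rk Q}{\gamma(c_2-c_1)}.$$
Letting $c_1\to c_0$ and $c_2\to c_3$ gives $\rk Q\ge\gamma\rk M$. Exchanging the roles of $M$ and $Q$ gives the opposite inequality.
\end{proof}

\subsection{Fourier transform on an annulus}\label{sc:annulus}
We construct the transform and its inverse at the same time. Fix $\eps=\pm1$ and a rational $\beta>0$; if $\eps=-1$, assume that $\beta<1$. Put
$$\gamma=1+\eps\beta,\qquad x=z^\eps,\qquad y=t^{-\eps}.$$
Let $M$ be pure of slope $\beta$ over an open interval $I\subset(0,1)$. Consider the operators
$$T=\eps\pi^{-1}\partial_x,\qquad w=T^{-\eps}.$$
By Lemma~\ref{lm:inverse}, $w^{\pm1}$ has spectral radius at most $r^{\pm\gamma}$ for $|\cdot|_r$. Since $M$ is dense in every $M(S)$, the operator $w$ has exponent $\gamma$. Let $Q$ be the sheaf given by Proposition~\ref{pp:exchange}.

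The operators $w-t$ and $T-y$ on $E_S$ differ by an invertible factor that commutes with both, so they have the same image. The operator $d/dy-\eps\pi x$ on $E_S$ commutes with $T-y$, and thus defines a connection on $Q$. Therefore $Q$ is locally free of rank $\gamma\rk M$. It is free, because $K$ is discretely valued. Denote this connection over $\cO(I^\gamma)$ by $\Four_\eps M$. As a topological vector space it is $M$, with the operators
\begin{equation}\label{eq:weyl}
y=\eps\pi^{-1}\partial_x,\qquad\partial_y=-\eps\pi x.
\end{equation}
For $\eps=1$, this is \eqref{eq:fourier}.

\begin{proposition}\label{pp:annulus}
$\Four_\eps M$ is pure of slope $\beta/\gamma$. The functor $\Four_\eps$ is an exact equivalence from pure connections of slope $\beta$ over $I$ to pure connections of slope $\beta/\gamma$ over $I^\gamma$, with inverse $\Four_{-\eps}$.
\end{proposition}
\begin{proof}
By continuity, it is enough to compute the radii at $s=r^\gamma$ for $r\in I\cap p^\Q$. Use the coordinate $y$, for which $|y|=r^{-\eps\gamma}$. Let $S$ be a segment containing $r$ in its interior. The continuity of the map $a$ gives
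$$|\partial_y^mv|_s\le C\,|(\pi x)^mv|_S\qquad(v\in M,\ m\in\Z).$$
Shrinking $S$, we obtain
\begin{equation}\label{eq:growth}
\limsup_{m\to\infty}|\partial_y^{\pm m}v|_s^{1/m}\le(\omega r^\eps)^{\pm1}.
\end{equation}
Note that $\omega r^\eps=\omega/(|y|r^\beta)$. By (R2) and the first bound in \eqref{eq:growth}, all radii of $F_s\otimes\Four_\eps M$ are at least $r^\beta$.

Let $P$ be the projection onto the summand whose radii exceed $r^\beta$. On this summand, $\partial_y$ has spectral radius less than $\omega r^\eps$. By the second bound,
$$Pv=\partial_y^m\,P\,\partial_y^{-m}v\longrightarrow0\qquad(m\to\infty).$$
So $Pv=0$ for all $v\in M$, and $P=0$. Thus all radii equal $r^\beta=s^{\beta/\gamma}$.

Applying \eqref{eq:weyl} with $\eps$ and then with $-\eps$ returns the operators $x$ and $\partial_x$. They determine the connection $M$, since Laurent polynomials are dense in $\cO(I)$. For the same reason, a morphism of connections is just a continuous linear map commuting with $x$ and $\partial_x$. This proves the equivalence. It is exact because it preserves underlying vector spaces.
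\end{proof}

Taking $I=(\rho,1)$ and letting $\rho\to1$, we obtain $\Four_\eps$ for connections over $\cR$.

\subsection{Frobenius structure}
\begin{lemma}\label{lm:frobenius}
If $M\in\cC^\beta$, then $\Four_\eps M\in\cC^{\beta/\gamma}$.
\end{lemma}
\begin{proof}
Choose $q$ such that $\varphi^*M\simeq M$, and let $\varphi$ also denote the map $t\mapsto t^q$. Write $\cE(f)$ for the rank one connection generated by $\exp(f)$. By construction, $(\Four_\eps M)(J)$ is the relative de Rham $H^1$, over $J$, of $M\otimes\cE(-\eps\pi xy)$ on the product of annuli $S\times J$. Here $J\Subset S^\gamma$.

Put $S_1=S^{1/q}$ and $J_1=J^{1/q}$. By finite flat base change, $(\varphi^*\Four_\eps M)(J_1)$ is the relative $H^1$ of $M\otimes\cE(-\eps\pi xy^q)$ on $S\times J_1$. Pullback along the finite \'etale map $\varphi:S_1\to S$ sends it to the relative $H^1$ of
$$\varphi^*M\otimes\cE(-\eps\pi x^qy^q)\quad\text{on }S_1\times J_1.$$
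This map is horizontal, and the trace shows that it is injective.

Dwork's function $\exp(\pi(u-u^q))$ is analytic and invertible on a disk of radius greater than one. Taking $u=xy$, we get $\cE(-\eps\pi x^qy^q)\simeq\cE(-\eps\pi xy)$ when $S$ and $J$ are close to $1$. Our maps are compatible as $J$ varies, so they give an injective morphism
$$\varphi^*\Four_\eps M\to\Four_\eps\varphi^*M\simeq\Four_\eps M$$
over $\cR$. An injective morphism between connections of equal rank is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{th:fourier}}
For $\cC^\beta$, take $\Four=\Four_1$ and apply Proposition~\ref{pp:annulus} and Lemma~\ref{lm:frobenius}. It remains to treat models. Let $N\in\cM^\beta$, and keep the notation of Section~\ref{sc:annulus}. By Proposition~\ref{pp:tight} and Lemma~\ref{lm:inverse}, $H^i(N)=H^i(N_\cR)=0$. So $w$ acts bijectively on $N\subset N^{an}$.

Put $\theta=z\partial_z$, choose a cyclic vector $v_0\in\widehat N$, and define a valuation on $\widehat N$ by
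$$\nu\Bigl(\sum_{i<\rk N}a_i\theta^iv_0\Bigr)=\min_i\bigl(\operatorname{ord}a_i-i\beta\bigr).$$
The Newton polygon of $\widehat N$ has the single slope $\beta>0$. Hence the companion matrix of $\theta$ lowers $\nu$ by exactly $\beta$, while differentiating the $a_i$ does not lower $\nu$. So $\theta$ lowers $\nu$ by exactly $\beta$, and $w$ raises $\nu$ by exactly $\gamma$.

Let $\Lambda=\{v\in N:\nu(v)\ge0\}$. This is a finite free $\cO([0,1))$-module, it is stable under $w$, and
$$N=\bigcup_mz^{-m}\Lambda=\bigcup_mw^{-m}\Lambda.$$
Since $\Lambda$ is dense in $\Lambda([0,b])$, Lemma~\ref{lm:inverse} shows that $w$ is an operator of exponent $\gamma$ on $\Lambda$. Proposition~\ref{pp:exchange} identifies $\Lambda$ with the sections of a coherent sheaf on the disk $|t|<1$, which extends $\Four_\eps(N^{an})$. This sheaf has no torsion at the origin, because $w$ is injective on $\Lambda$. So it is free.

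Thus $N=\Lambda[t^{-1}]$ is a finite free module over the ring $\cB$ in the variable $t$. It is stable under $\partial_y=-\eps\pi x$. We denote this connection by $\Four_\eps N$. By construction, $(\Four_\eps N)^{an}=\Four_\eps(N^{an})$. Hence $(\Four_\eps N)_\cR=\Four_\eps(N_\cR)$, and $\Four_\eps N\in\cM^{\beta/\gamma}$ by Lemma~\ref{lm:frobenius}.

A morphism $N\to N'$ is the same as a morphism $N^{an}\to N'^{an}$ that maps $N$ into $N'$. The subspace $N\subset N^{an}$ is unchanged by the transform, so $\Four_\eps$ and $\Four_{-\eps}$ are mutually inverse exact equivalences on pure models. Finally, $z^m\Lambda$ and $w^m\Lambda$ are cut out by $\nu\ge m$ and $\nu\ge m\gamma$. They define the same topology, and therefore $N$ and $\Four_\eps N$ have the same completion. \qed

\begin{corollary}\label{co:tight}
For $N\in\cM^\beta$ with $\beta>0$, the connection $\END(N)$ is tight if and only if $\END(\Four N)$ is.
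\end{corollary}
\begin{proof}
The spaces $H^0(\END N)$ and $H^1(\END N)$ classify endomorphisms and self-extensions of $N$. Since $\cM^\beta$ and $\cM^{\beta'}$ are closed under extensions, $\Four$ preserves both spaces. By \eqref{eq:index}, $\delta(\END N)=\delta(\END\Four N)$.

Endomorphisms of $\widehat N$ are the continuous linear maps commuting with $z$ and $\partial_z$. By \eqref{eq:weyl}, these are exactly the endomorphisms of $\widehat{\Four N}$.
\end{proof}

\section{Construction of the lifting}\label{sc:lifting}

\subsection{Leading characters}
Let $G^s$ and $G^{s+}$ be the ramification subgroups in the upper numbering. For an integer $s>0$, let $\Psi_s$ be the set of non-trivial finite order characters of $G^s/G^{s+}$. The roots of unity of order prime to $p$ act on $\Psi_s$ by rotating the coordinate. The following lemma is classical (compare \cite[\S8.5]{Ka}); we include the proof.

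\begin{lemma}\label{lm:character}
Every $\psi\in\Psi_s$ extends to a character of $G$ of $p$-power order. A root of unity $\zeta$ of order prime to $p$ fixes $\psi$ only if $\zeta^s=1$.
\end{lemma}
\begin{proof}
Enlarge $k$, and put $F=k((z))$. Choose a totally ramified finite Galois extension $F_2/F$ such that $\Gal(F_2/F)^{s+}=1$ and $\psi$ factors through $\Gal(F_2/F)^s$. Let $F_1$ be the fixed field of $\Gal(F_2/F)^s$. Let $m$ be the lower index for $F_1/F$ that corresponds to the upper index $s$. Then $m$ is an integer, and $G^s$ is the $m$-th upper ramification group of $F_1$.

All breaks of $F_1/F$ are less than $s$. So the norm gives an isomorphism of graded pieces of unit groups \cite[V, \S6]{Se}
$$U^m_{F_1}/U^{m+1}_{F_1}\simeq U^s_F/U^{s+1}_F.$$
By local class field theory, $\psi$ gives a character of the left-hand side. Transport it to the right-hand side and extend it to a character of $F^\times$ of $p$-power order. The corresponding Galois character extends $\psi$.

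Finally, $\zeta$ acts on $U_F^s/U_F^{s+1}\simeq k$ as multiplication by $\zeta^s$. A non-trivial additive character of $k$ is fixed only by multiplication by $1$.
\end{proof}

\begin{lemma}\label{lm:exponential}
For every $\psi\in\Psi_s$, there is $L_\psi\in\cM^s$ of rank one such that $G^s$ acts on $(L_\psi)_\cR$ by $\psi$.
\end{lemma}
\begin{proof}
Extend $\psi$ by Lemma~\ref{lm:character}. The extension has Swan conductor $s$. So it is given by a Witt vector $(f_0,\dots,f_m)$ of polynomials in $z^{-1}$ without constant terms, with $p^{m-i}\deg f_i\le s$. Lift the $f_i$ to characteristic zero without raising their degrees. The ghost components $g_0,\dots,g_m$ of the lift have degree at most $s$.

By \cite{Pu}, the character corresponds to the connection generated by $\exp(\sum_i\pi_{m-i}g_i/p^i)$, where $\pi_j=\zeta_{j}-1$ for a suitable compatible system of roots of unity $\zeta_j$ of order $p^{j+1}$. This connection is defined over $\cB$ and has formal slope at most $s$. Now apply Lemma~\ref{lm:rankone}.
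\end{proof}

We fix such an $L_\psi$ for each $\psi$. If $e$ is prime to $ps$, then $\mu_e$ acts freely on $\Psi_s$ by Lemma~\ref{lm:character}. We also fix a set $\Sigma_{s,e}$ of representatives of its orbits.

\begin{lemma}\label{lm:descent}
Let $M\in\cC^{s/e}$, where $s>0$ and $e$ is prime to $ps$. Then
$$M\simeq[e]_*\Bigl(\bigoplus_{\psi\in\Sigma_{s,e}}(L_\psi)_\cR\otimes M_\psi\Bigr).$$
Here the $M_\psi\in\cC$ depend additively on $M$, have slopes less than $s$, and satisfy $\sum_\psi\rk M_\psi=\rk M/e$.
\end{lemma}
\begin{proof}
We use \eqref{eq:monodromy}. All slopes of $[e]^*M$ equal $s$. So $G^s$ acts on it through an abelian quotient, by characters from $\Psi_s$. These characters extend to $G$, hence their eigenspaces are subobjects. The $\psi$-eigenspace has the form $(L_\psi)_\cR\otimes M_\psi$, where $G^s$ acts trivially on $M_\psi$. The covering group $\mu_e$ permutes the eigenspaces freely. Therefore $M$ is induced from the sum of one eigenspace in each orbit.
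\end{proof}

\subsection{Proof of Theorem~\ref{th:local}}
Write $M=\bigoplus M^\beta$ for the decomposition of $M\in\cC$ by slopes. We first construct a model $\Lift M$ of every $M$ such that
\begin{enumerate}
\item[(i)] $\Lift M=\bigoplus\Lift(M^\beta)$, with $\Lift(M^\beta)\in\cM^\beta$;
\item[(ii)] $\END(\Lift M)$ is tight.
\end{enumerate}
We use induction on the pair $(\rk M,\irreg M)$, ordered lexicographically.

\emph{Case 1: $M$ has several slopes.} Define $\Lift M$ by (i). For $\beta_1\ne\beta_2$, the connection $\HOM(\Lift M^{\beta_1},\Lift M^{\beta_2})$ is pure of slope $\max(\beta_1,\beta_2)>0$ by (R1), and so it is tight. Thus (ii) follows by induction.

\emph{Case 2: $M$ has slope zero.} The representation is tame. So $M$ has a basis in which $z\partial_z$ acts by a constant matrix $C$ with eigenvalues in $\Z_{(p)}\cap[0,1)$, and $C$ is unique up to conjugacy. Let $\Lift M$ be the $\cB$-span of this basis. All its radii equal $1$. The connection $\END(\Lift M)$ has constant matrix $\operatorname{ad}C$, with no non-zero integer eigenvalues. Hence it has $\delta=0$, and its formal horizontal sections are constant. This proves (ii).

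\emph{Case 3: $M$ has a single slope $s/e>0$, in lowest terms, and $p\nmid e$.} Apply Lemma~\ref{lm:descent}. Each $M_\psi$ has smaller rank than $M$, or the same rank and smaller irregularity. So we can put
$$\Lift M=[e]_*\Bigl(\bigoplus_{\psi\in\Sigma_{s,e}}L_\psi\otimes\Lift M_\psi\Bigr).$$
Then $[e]^*\Lift M$ is the direct sum of the connections
$$N_{\zeta,\psi}=\zeta^*(L_\psi\otimes\Lift M_\psi)\qquad(\zeta\in\mu_e,\ \psi\in\Sigma_{s,e}).$$
By induction, the radii of $\Lift M_\psi$ at any $r\in(0,1)$ exceed $r^s$. By (R1), each $N_{\zeta,\psi}$ is pure of slope $s$. Hence $\Lift M$ is pure of slope $s/e$.

For (ii), it suffices by Proposition~\ref{pp:tight} to show that each $\HOM(N_{\zeta,\psi},N_{\zeta',\psi'})$ is tight. If the two indices agree, this connection is $\zeta^*\END(\Lift M_\psi)$, which is tight by induction. Otherwise, $\zeta^*\psi\ne\zeta'^*\psi'$. Then $\HOM(\zeta^*L_\psi,\zeta'^*L_{\psi'})$ has $p$-adic slope $s$ and formal slope at most $s$, so it is pure of slope $s$ by Lemma~\ref{lm:rankone}. The other tensor factor $\HOM(\zeta^*\Lift M_\psi,\zeta'^*\Lift M_{\psi'})$ has radii greater than $r^s$. The product is thus pure of slope $s>0$, and hence tight.

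\emph{Case 4: $M$ has a single slope $s/e$, in lowest terms, and $p\mid e$.} By Theorem~\ref{th:fourier}, $\Four M$ has slope $s/(e+s)$ and rank $(e+s)\rk M/e$. Since $p\mid e$ and $p\nmid s$, the new denominator $e+s$ is prime to $ps$. So Lemma~\ref{lm:descent} applies to $\Four M$, and the connections $(\Four M)_\psi$ have total rank
$$\frac{\rk\Four M}{e+s}=\frac{\rk M}e<\rk M.$$
The induction hypothesis applies to them. Case~3 therefore gives a pure model $\Lift(\Four M)$ that satisfies (ii). Put
$$\Lift M=\Four^{-1}\Lift(\Four M).$$
This is a pure model of $M$ by Theorem~\ref{th:fourier}, and it satisfies (ii) by Corollary~\ref{co:tight}. The construction is complete.

With our choices of $L_\psi$ and $\Sigma_{s,e}$ fixed, each step commutes with direct sums. The same induction thus gives $\Lift(M\oplus M')\simeq\Lift M\oplus\Lift M'$. So $\HOM(\Lift M,\Lift M')$ is a direct summand of $\END(\Lift(M\oplus M'))$, and it is tight. This proves parts (2) and (3) of the theorem, by Proposition~\ref{pp:tight}. Part (1) follows from (i).

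By (3) for $i=0$, each morphism $M\to M'$ extends uniquely to $\Lift M\to\Lift M'$, which makes $\Lift$ a functor. Connections over $\cB$ form an abelian category, and $N\mapsto N_\cR$ is exact and preserves rank. A complex of connections over $\cB$ is therefore exact if it becomes exact over $\cR$. So $\Lift$ is exact. \qed

\section{Connections on curves}\label{sc:curves}

\subsection{Proof of Theorem~\ref{th:global}}
Let $z_d$ be the chosen coordinate along $d\in D$. It identifies the residue disk of $d$ with the open unit disk. Let $W_\rho$ be the complement in $X_K^{an}$ of the disks $|z_d|\le\rho$. An object $E\in\Isoc(U_k)$ is a vector bundle with connection on $W_\rho$, for $\rho$ close to $1$. Its rigid cohomology is the direct limit of its de Rham cohomology on the $W_\rho$.

For $\rho$ close to $1$, the isomorphisms $(\Lift E_d)_\cR\simeq E_d$ are defined on the annuli $\rho<|z_d|<1$. Use them to glue $E$ with the connections $\Lift E_d$ on the residue disks. After choosing a lattice in each $\Lift E_d$, we obtain a vector bundle on $X_K^{an}$ with a connection that is meromorphic along $D$. By rigid GAGA it is algebraic. Let $\Lift E$ be its restriction to $U_K$.

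This does not depend on the lattices, and it defines an exact functor with $(\Lift E)^\dagger\simeq E$. The formal completion of $\Lift E$ at $d$ is $\widehat{\Lift E_d}$. So Theorem~\ref{th:local} gives (1) and the equality of rigidity indices.

Put $H=\HOM(\Lift E,\Lift E')$ and $H_d=\HOM(\Lift E_d,\Lift E'_d)$. By GAGA, $H^\bullet_{dR}(U_K,H)$ is computed by the meromorphic de Rham complex on $X^{an}_K$. Apply the Mayer--Vietoris sequence for the covering by $W_\rho$ and the residue disks, and let $\rho\to1$. We get an exact sequence
$$\dots\to H^i_{dR}(U_K,H)\to H^i_{rig}(U_k,H^\dagger)\oplus\bigoplus_dH^i(H_d)\to\bigoplus_dH^i((H_d)_\cR)\to\cdots.$$
The maps $H^i(H_d)\to H^i((H_d)_\cR)$ are bijective by Theorem~\ref{th:local}. This proves (2). For $i=0$, it shows that $\Lift$ is fully faithful.

Finally, a subobject of $E$ gives a subconnection of $\Lift E$ of the same rank, by exactness. Conversely, a subconnection $V\subset\Lift E$ gives $V^\dagger\subset E$. It lies in $\Isoc(U_k)$, because overconvergence and membership in $\cC$ pass to subconnections. This proves the claim about irreducibility. \qed

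\subsection{Proof of Corollary~\ref{co:ladic}}
After a constant twist, we may assume that $\det\mathcal F$ has finite order. Choose an isomorphism $\overline\Q_\ell\simeq\overline\Q_p$. We use the Langlands correspondence of L.~Lafforgue \cite{Laf} and T.~Abe \cite{Ab}. It gives an overconvergent $F$-isocrystal $E$ with the same Frobenius characteristic polynomials as $\mathcal F$ at all closed points of $U_k$. The correspondence preserves irreducibility and the local monodromy at the points of $D$. (The latter is Deligne's argument \cite[Th\'eor\`eme 9.8]{De}, with the product formula of \cite{AM} on the $p$-adic side; purity determines the nilpotent part.)

Since $\mathcal F$ remains irreducible over all finite extensions of $k$, the isocrystal underlying $E$ is irreducible. By Theorem~\ref{th:global}, $\Lift E$ is irreducible and has the same rank, slopes, and rigidity index as $\mathcal F$. The Euler characteristics agree because the Grothendieck--Ogg--Shafarevich formula and Deligne's formula for connections express them in the same way through rank and slopes. \qed

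\begin{thebibliography}{99}
\bibitem{Ab} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).
\bibitem{AM} T.~Abe and A.~Marmora, \emph{Product formula for $p$-adic epsilon factors}, J. Inst. Math. Jussieu 14 (2015).
\bibitem{An} Y.~Andr\'e, \emph{Filtrations de type Hasse--Arf et monodromie $p$-adique}, Invent. Math. 148 (2002).
\bibitem{An2} Y.~Andr\'e, \emph{Repr\'esentations galoisiennes et op\'erateurs de Bessel $p$-adiques}, Ann. Inst. Fourier 52 (2002).
\bibitem{Ar} D.~Arinkin, \emph{Fourier transform and middle convolution for irregular $\mathcal D$-modules}, arXiv preprint (2008).
\bibitem{Ar2} D.~Arinkin, \emph{Rigid irregular connections on $\mathbb P^1$}, Compos. Math. 146 (2010).
\bibitem{BE} S.~Bloch and H.~Esnault, \emph{Local Fourier transforms and rigidity for $\mathcal D$-modules}, Asian J. Math. 8 (2004).
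\bibitem{CM3} G.~Christol and Z.~Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques III}, Ann. of Math. 151 (2000).
\bibitem{CM4} G.~Christol and Z.~Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques IV}, Invent. Math. 143 (2001).
\bibitem{Cr} R.~Crew, \emph{Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{Cr12} R.~Crew, \emph{Arithmetic $\mathcal D$-modules on the unit disk}, Compos. Math. 148 (2012).
\bibitem{De} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, Springer, 1973.
\bibitem{Dw} B.~Dwork, \emph{Bessel functions as $p$-adic functions of the argument}, Duke Math. J. 41 (1974).
\bibitem{DR} B.~Dwork and P.~Robba, \emph{On ordinary linear $p$-adic differential equations}, Trans. Amer. Math. Soc. 231 (1977).
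\bibitem{Ga} Y.~Gao, \emph{Comparison between formal slopes and $p$-adic slopes}, arXiv:2511.18809.
\bibitem{GL} R.~Garc\'ia L\'opez, \emph{Microlocalization and stationary phase}, Asian J. Math. 8 (2004).
\bibitem{He} G.~Henniart, \emph{La conjecture de Langlands locale num\'erique pour $\mathrm{GL}(n)$}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem{Ka} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton, 1990.
\bibitem{Ke04} K.~Kedlaya, \emph{A $p$-adic local monodromy theorem}, Ann. of Math. 160 (2004).
\bibitem{Ke} K.~Kedlaya, \emph{$p$-adic differential equations}, Cambridge Univ. Press, 2010.
\bibitem{Ki} R.~Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).
\bibitem{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
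\bibitem{La} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
\bibitem{Ma95} S.~Matsuda, \emph{Local indices of $p$-adic differential operators corresponding to Artin--Schreier--Witt coverings}, Duke Math. J. 77 (1995).
\bibitem{Ma02} S.~Matsuda, \emph{Katz correspondence for quasi-unipotent overconvergent isocrystals}, Compos. Math. 134 (2002).
\bibitem{Me} Z.~Mebkhout, \emph{Analogue $p$-adique du th\'eor\`eme de Turrittin et le th\'eor\`eme de la monodromie $p$-adique}, Invent. Math. 148 (2002).
\bibitem{PP} J.~Poineau and A.~Pulita, \emph{The convergence Newton polygon of a $p$-adic differential equation V: local index theorems}, arXiv:1309.3940.
\bibitem{Pu} A.~Pulita, \emph{Rank one solvable $p$-adic differential equations and finite abelian characters via Lubin--Tate groups}, Math. Ann. 337 (2007).
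\bibitem{Ro} P.~Robba, \emph{Indice d'un op\'erateur diff\'erentiel $p$-adique IV}, Ann. Inst. Fourier 35 (1985).
\bibitem{Se} J.-P.~Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer, 1979.
\bibitem{Sp} S.~Sperber, \emph{$p$-adic hypergeometric functions and their cohomology}, Duke Math. J. 44 (1977).
\bibitem{Ts} N.~Tsuzuki, \emph{The local index and the Swan conductor}, Compos. Math. 111 (1998).
\bibitem{XY} D.~Xu and L.~Yi, \emph{Frobenius structure on rigid connections and arithmetic applications}, arXiv:2603.09252.
\bibitem{XZ} D.~Xu and X.~Zhu, \emph{Bessel $F$-isocrystals for reductive groups}, Invent. Math. 227 (2022).
\end{thebibliography}
\end{document}
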